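# Higher direct images of polarized log Hodge structures over an arbitrary base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the higher direct images of a variation of polarized log Hodge structure under a projective, log smooth, saturated, vertical morphism are again variations of polarized log Hodge structure. The base is an arbitrary fs log analytic space, and "projective" can be weakened to "Kähler". This settles the pure case of the direct image conjecture of Kato–Nakayama–Usui. The proof develops harmonic theory for a smoothing that exists only modulo negligible errors.

## 1. Introduction

The following conjecture says that a log smooth fibre carries the full limit Hodge theory of a degeneration, whether or not it can be smoothed. We write LVPH for a logarithmic variation of polarized Hodge structure, as in [KNU, §4.1].

**Conjecture** ([KNU, 5.1.1–5.1.2]; for constant coefficients see [FN1, Remark 2.6.1]). *Let $f:X\to Y$ be a projective, log smooth, saturated, vertical morphism of fs log analytic spaces. Let $H$ be an LVPH of weight $w$ on $X$. Then $R^mf^{\log}_*H$ underlies an LVPH of weight $w+m$ on $Y$.*

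To our knowledge, the best previous results cover these cases:

* $Y$ is log smooth (Kato–Matsubara–Nakayama [KMN]).
* $H=\mathbb Z$ and $Y$ has log rank at most one (Fujisawa–Nakayama [FN1]). That paper also proves Hodge–de Rham degeneration and hard Lefschetz for $H=\mathbb Z$ over any base.
* $H=\mathbb Z$ and $f$ is semistable, so that $X$ and $Y$ have free log structures (Fujisawa–Nakayama [FN2], using [Fu]).
* $H=\mathbb Z$ and $f$ is a relative curve [KNU, 5.2.1].

We know of no previous result for general $H$ over a base that is not log smooth, even the standard log point. An example of Kato [FN2, 4.5] shows that positivity cannot be tested by pulling back to standard log points.

### Results

Let $f:X\to Y$ be proper, log smooth, saturated and vertical, of relative dimension $n$. Let $R$ be $\mathbb Z$, $\mathbb Q$ or $\mathbb R$. A *relative Kähler class* is a section $\kappa$ of $R^2f_*(R\otimes\mathbb Q)$ that vanishes in $R^2f_*\mathcal O_X$ and is a Kähler class on the analytic space underlying each fibre. The Chern class of a relatively ample line bundle is an example.

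Let $H=(H_R,\mathcal E,F,S)$ be an $R$-LVPH of weight $w$ on $X$, with Hodge bundle $\mathcal E$ and polarization $S$. Put
$$\mathrm{DR}=\omega^\bullet_{X/Y}\otimes\mathcal E,\qquad F^p\mathrm{DR}^j=\omega^j_{X/Y}\otimes F^{p-j}\mathcal E .$$

**Theorem A.** *Suppose $f$ has a relative Kähler class $\kappa$.*

1. *The spectral sequence $R^mf_*\mathrm{Gr}^p_F\mathrm{DR}\Rightarrow R^mf_*\mathrm{DR}$ degenerates at $E_1$. Its $E_1$-terms are locally free and commute with base change.*
2. *The map $\kappa^k:R^{n-k}f^{\log}_*H_{\mathbb R}\to R^{n+k}f^{\log}_*H_{\mathbb R}$ is an isomorphism for $k\ge0$.*
3. *$(R^mf^{\log}_*H_R,\ R^mf_*\mathrm{DR},\ F,\ S_m)$ is an $R$-LVPH of weight $w+m$ on $Y$.*

Here $S_m$ is the usual form. The Lefschetz summands are orthogonal, and for primitive $u,v$ of degree $j=m-2k$,
$$S_m(\kappa^ku,\kappa^kv)=(-1)^{j(j-1)/2}\,\mathrm{Tr}\big(\kappa^{n-j}\cup S(u\cup v)\big).$$

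**Corollary B** (the conjecture of [FN1, Remark 2.6.1]). *For every projective, log smooth, exact, vertical morphism, $R^mf^{\log}_*\mathbb Z$ with its Hodge filtration and the form $S_m$ is a polarized log Hodge structure in the Kummer étale sense.*

**Theorem C.** *In Theorem A, suppose that $Y$ is a log point.*

1. *The connected components of the fibres of $f^{\log}$ are rationally formal.*
2. *If $\mathcal L$ is ample on $X$, then $H^m(X,\mathrm{Gr}^p_F\mathrm{DR}\otimes\mathcal L)=0$ for all $p$ and all $m>n$.*

In [KNU, 5.1.1] a mixed statement is also expected, for mixed coefficients or non-vertical $f$. We do not prove it here.

### Method

Over a log point, $X$ has local smoothings that glue up to exponentially small errors. The variation $H$ extends to them up to errors of the same size. Their geometry degenerates only polynomially in the logarithm of the smoothing parameter.

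We therefore work with quantities of polynomial growth modulo quantities of rapid decay. In this setting the gluing is exact, and we prove the Hodge theorem there. This gives a polarized Hodge structure over an ordered field, and hence the required real inequalities.

The field is Robinson's [Ro], and the function algebras are of Colombeau's type [Co]. The use of smooth functions of logarithmic growth, and the proposal to attack the conjecture with harmonic forms, come from [KMN] and [KNU].

## 2. Quoted results

### Log geometry

For an fs monoid $Q$, written multiplicatively, let $\mathbb A_Q=\mathrm{Hom}(Q,\mathbb C)$ be its toric variety.

**(L1)** The morphism $f$ is flat with reduced fibres. Suppose $Y=s$ is the log point with log structure $P\times\mathbb C^\times$, viewed as the vertex of $\mathbb A_P$. Each $x\in X$ has a neighbourhood isomorphic to an open subset of the fibre $T_s$ of
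$$T=\mathbb A_Q\to\mathbb A_P,\qquad Q=\overline M_{X,x}\times\mathbb Z^k,$$
with $x$ in the closed orbit. The map $P\to\overline M_{X,x}$ is injective and exact, and $Q^{\rm gp}/P^{\rm gp}\cong\mathbb Z^n$. By verticality, every element of $Q$ divides an element of $P$. We call this a *chart centred at $x$*. See [KNU, §2.1] and [IKN, Appendix].

**(L2)** The fibres of $f^{\log}$ are compact oriented topological $2n$-manifolds. There is a trace map $R^{2n}f^{\log}_*\mathbb Z\to\mathbb Z$. On each fibre it extends integration over the dense open set where $f$ is strict [NO, §5].

**(L3)** The map $\mathcal O_Y^{\log}\otimes H_{\mathbb R}\to\mathcal O_X^{\log}\otimes\mathrm{DR}$ is a quasi-isomorphism. The sheaves $R^mf^{\log}_*H_R$ are local systems, with unipotent local monodromy over $\mathbb R$. The sheaves $R^mf_*\mathrm{DR}$ are locally free, and the induced map
$$\iota:\mathcal O_Y^{\log}\otimes R^mf_*\mathrm{DR}\to\mathcal O_Y^{\log}\otimes R^mf^{\log}_*H_{\mathbb R}$$
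is an isomorphism. See [IKN, Theorems (5.1), (6.3)] and [KN].

As in [KNU, 5.1.4], the resulting connection on $R^mf_*\mathrm{DR}$ is the connecting map of
$$0\to\omega^1_Y\otimes\mathrm{DR}[-1]\to(\omega_X^\bullet/\omega_Y^2\wedge\omega_X^{\bullet-2})\otimes\mathcal E\to\mathrm{DR}\to0 .$$
Taking $F^p$ gives an exact sequence with $F^{p-1}\mathrm{DR}$ on the left. So this connection satisfies Griffiths transversality.

### Nilpotent orbits

Let $\mathcal D\subset\check{\mathcal D}$ be a period domain for a real vector space $(V,S)$. Let $N_1,\dots,N_r$ be commuting nilpotent infinitesimal isometries of $V$, and let $F\in\check{\mathcal D}$. Then $(N_1,\dots,N_r;F)$ is a *nilpotent orbit* if $N_jF^p\subset F^{p-1}$ and $\exp(\sum z_jN_j)F\in\mathcal D$ whenever all $\mathrm{Im}\,z_j$ are large.

**(H1)** Let $\Psi:(\mathbb C^{r+k},0)\to\check{\mathcal D}$ be holomorphic, with $(N_1,\dots,N_r;\Psi(0))$ a nilpotent orbit. If $\exp(\sum z_jN_j)\Psi(e^{2\pi iz},u)$ is horizontal, it takes values in $\mathcal D$ when $(e^{2\pi iz},u)$ is near $0$ [CK2, Theorem 2.8].

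**(H2)** Suppose $N_jF^p\subset F^{p-1}$ for all $j,p$. Then $(N_1,\dots,N_r;F)$ is a nilpotent orbit if and only if two conditions hold for $N\in\sum\mathbb R_{>0}N_j$: each $(N;F)$ is a nilpotent orbit, and the weight filtration $W(N)$ is independent of $N$. See [CK1, Theorem 3.3], [Sc, Theorem 6.16] and [CKS, Proposition 4.66].

**(H3)** Horizontal holomorphic maps from a disc to $\mathcal D$ decrease distances, for the Poincaré metric and a suitable invariant metric on $\mathcal D$ [Sc, §3].

Statements (H1) and (H2) are recalled for real coefficients in [CF, §2].

### The local form of an LVPH

Take a chart centred at $x$, let $V$ be a stalk of $H_{\mathbb R}$ over $x$, and put $\zeta(q)=(2\pi i)^{-1}\log q$. By [KNU, §§4.1–4.2], the Hodge filtration near $x$ is
$$F=\exp(N(\zeta))\,\Psi .$$
Here $\Psi:(X,x)\to\check{\mathcal D}$ is holomorphic, and the linear map $N:\mathrm{Hom}(Q^{\rm gp},\mathbb R)\to\mathrm{End}\,V$ gives the monodromy logarithms.

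Let $\partial_h$ be the invariant derivation with $\partial_hq=2\pi i\,h(q)\,q$. The transversality and positivity axioms say
$$(\partial_h+N(h))\Psi^p\subset\Psi^{p-1}\quad\text{for all }h,\tag{2.1}$$
$$\exp(N(\zeta))\Psi(x)\in\mathcal D\quad\text{if }\mathrm{Im}\,\zeta(q)\gg0\text{ for all }1\ne q\in\overline M_{X,x}.\tag{2.2}$$
The remaining axiom, admissibility, follows from these [KNU, 4.1.6(5)].

## 3. The asymptotic fibre

In §§3–6, $Y=s$ is a log point as in (L1). We may assume that $X$ is connected.

### 3.1. The field

Let $\sigma=\mathrm{Hom}(P,\mathbb R_{\ge0})$, with interior $\sigma^\circ$. Fix a compact set $\Sigma\subset\sigma^\circ$, real numbers $y_\nu\ge2$ tending to infinity, and elements $\eta_\nu\in y_\nu\Sigma$. Fix also a nonprincipal ultrafilter on the indices $\nu$; the words "almost all" refer to it. We often omit $\nu$. Constants $c,C>0$ never depend on $\nu$.

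A sequence of complex numbers $a_\nu$ is *moderate* if, for some $C$, we have $|a_\nu|\le y^C$ for almost all $\nu$. It is *negligible* if, for every $C$, we have $|a_\nu|\le y^{-C}$ for almost all $\nu$.

A sequence that is not negligible satisfies $|a_\nu|\ge y^{-C}$ for some $C$ and almost all $\nu$. Hence moderate sequences modulo negligible ones form a field $\mathbb K=\mathbb K_{\mathbb R}[i]$, where $\mathbb K_{\mathbb R}\supset\mathbb R$ is ordered. A positive element is represented by a sequence that is positive for almost all $\nu$.

Define $t_\nu\in\mathbb A_P$ by $t_\nu(a)=e^{-2\pi\eta_\nu(a)}$. These points converge in $\mathbb A_P^{\log}$ to a point $t\in s^{\log}$. Let $Z$ be the fibre of $f^{\log}$ over $t$, with projection $\tau:Z\to X$.

### 3.2. Forms in one chart

Let $T$ be a chart. Write $T_\nu$ for its fibre over $t_\nu$, and $T_t$ for the fibre of $T^{\log}$ over $t$. Thus $Z$ is locally an open subset of $T_t$.

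By verticality, $T_\nu$ lies in the open torus of $T$. Choose $q_1,\dots,q_n\in Q^{\rm gp}$ inducing a basis of $Q^{\rm gp}/P^{\rm gp}$. The coordinates $z_j=\zeta(q_j)$ identify $T_\nu$ with $(\mathbb C/\mathbb Z)^n$.

Let $B\subset T^{\log}$ be compact. Each $q\in Q$ is bounded on $B$ and divides an element of $P$. Therefore, for each $q\in Q^{\rm gp}$,
$$|\mathrm{Im}\,\zeta(q)|\le Cy\quad\text{on }B\cap T_\nu.\tag{3.1}$$
If $B$ misses $T_t$, it misses $T_\nu$ for large $\nu$.

Embed $T$ in $\mathbb C^l$ using generators of $Q$. For a face $G$ of $Q$ with $G\cap P=\{1\}$, define $r_G:T\to T_s$ by $r_G^*q=q$ for $q\in G$ and $r_G^*q=0$ otherwise. This map is torus-equivariant and fixes the closed orbit.

**Lemma 3.1.** *There is $c>0$ such that, for large $\nu$, every $p\in B\cap T_\nu$ satisfies $|p-r_G(p)|\le e^{-cy}$ for some such $G$.*

*Proof.* Let $G$ be the face generated by those generators $g$ with $|g(p)|\ge e^{-\varepsilon y}$. Each $q\in G$ divides a power of their product. So $|q(p)|\ge C^{-1}e^{-C\varepsilon y}$, with $C$ depending only on $q$ and $B$.

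The generators $a\neq1$ of $P$ satisfy $|a(p)|\le e^{-c_0y}$ for some $c_0>0$, since $\Sigma\subset\sigma^\circ$ is compact. For small $\varepsilon$ and large $\nu$, none of them lies in $G$, so $G\cap P=\{1\}$. The coordinates changed by $r_G$ have modulus less than $e^{-\varepsilon y}$. ∎

Let $W\subset T^{\log}$ be open. Call a sequence $u_\nu\in C^\infty(W\cap T_\nu)$ *moderate* (resp. *negligible*) if $\sup_{B\cap T_\nu}|\partial^\gamma u_\nu|$ is moderate (resp. negligible) for every compact $B\subset W$ and every derivative $\partial^\gamma$ in $z,\bar z$. Let $\mathcal A(W)$ be the quotient ring. There are two basic examples.

**(a)** The space $T^{\log}$ is closed in $\mathbb C^l\times\mathrm{Hom}(Q^{\rm gp},S^1)$. The fields $\partial/\partial z_j$ come from the torus action, so they extend smoothly to this manifold. Hence a smooth function on it restricts to a sequence all of whose derivatives are locally bounded, uniformly in $\nu$.

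A smooth function on an open subset of $\mathbb C^l$ that vanishes on $T_s$ gives a negligible sequence. Indeed its derivatives $\partial^\gamma$ also vanish on $T_s$, and Lemma 3.1 applies.

**(b)** Sections of $\mathcal O_T^{\log}$ give moderate sequences, by (3.1). Let $I\subset\mathcal O_T$ be the ideal generated by $P\setminus\{1\}$. Sections of $I\mathcal O_T^{\log}$ give negligible sequences.

Partitions of unity of type (a) show that $\mathcal A$ is a sheaf. It is supported on $T_t$. Define sheaves of forms $\mathcal A^{p,q}$ in the same way, coefficient by coefficient.

### 3.3. Gluing

**Lemma 3.2.** *These sheaves glue canonically to a sheaf of bigraded $\mathbb K$-algebras $\mathcal A^{\bullet,\bullet}$ on $Z$, with $\partial$, $\bar\partial$ and complex conjugation.*

*Proof.* Let $T,T'$ be two charts containing $x\in X$. A *lift* is a germ of log morphism $\phi:(T,x)\to(T',x)$ over $\mathbb A_P$ that induces the identity of $X$. To give a lift is to lift $Q'^{\rm gp}\to M^{\rm gp}_{X,x}$ to $M^{\rm gp}_{T,x}$, compatibly with $P$.

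The map $M^{\rm gp}_{T,x}\to M^{\rm gp}_{X,x}$ is surjective with kernel $1+I$, and $Q'^{\rm gp}/P^{\rm gp}$ is free. So lifts exist, and they form a torsor under $\mathrm{Hom}(Q'^{\rm gp}/P^{\rm gp},1+I)$.

Every lift is an isomorphism. Its composite with a lift in the other direction fixes the generators of $I$ and is the identity modulo $I$. This endomorphism of the analytic local ring is surjective on the cotangent space, hence surjective, hence bijective.

Each $\phi^*q_j'$ is a monomial times a unit. So on $T_\nu$,
$$z_j'\circ\phi=\sum_k a_{jk}z_k+b_{j,\nu}+g_j,\qquad a_{jk}\in\mathbb Z,\quad b_{j,\nu}\in\mathbb C,\quad g_j\in\mathcal O_{T,x}.$$
All derivatives of positive order of $\phi|_{T_\nu}$ and of its inverse are therefore bounded uniformly in $\nu$. Thus $\phi^*$ preserves moderate forms and negligible forms.

Two lifts are joined by a path of lifts $\phi_\lambda$ with $z_j'\circ\phi_\lambda=z_j'\circ\phi_0+\lambda e_j$ and $e_j\in I$. For a moderate form $u$, the difference
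$$\phi_1^*u-\phi_0^*u=\int_0^1\frac{d}{d\lambda}\phi_\lambda^*u\,d\lambda$$
is negligible, because the $e_j$ are. So $\phi^*$ is independent of the lift. This also gives the cocycle condition. ∎

Let $C_X^\infty$ be the sheaf of functions on $X$ that extend smoothly under local embeddings. Examples (a) and (b) give a ring map $\tau^{-1}C_X^\infty\to\mathcal A$ and a map of differential graded algebras
$$(\mathcal O_X^{\log}\otimes\omega^\bullet_{X/s})|_Z\to\mathcal A^{\bullet}.\tag{3.2}$$
The latter has image in $\mathcal A^{\bullet,0}$. On $\mathcal O^{\log}_{s,t}$ it is the specialization $\zeta(a)\mapsto i\eta(a)\in\mathbb K$.

Call a Hermitian matrix over $\mathcal A$ *positive* if locally it has a representative that is $\ge y^{-C}$ for almost all $\nu$. The inverse and the square root of a positive function belong to $\mathcal A$, by the chain rule. In particular the Gram–Schmidt process works over $\mathcal A$.

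Given a finite cover of $Z$ by open subsets of charts, choose subordinate real bump functions $b_\alpha$ of type (a) with no common zero on $Z$. Then $\chi_\alpha=b_\alpha(\sum b_\beta^2)^{-1/2}$ satisfies $\sum\chi_\alpha^2=1$. So all $\mathcal A$-modules are fine.

### 3.4. Cohomology and integration

**Lemma 3.3.** *The complex $(\mathcal A^\bullet,d)$ is a resolution of the constant sheaf $\mathbb K$ on $Z$.*

*Proof.* Let $\xi\in Z$, and use a chart centred at $x=\tau(\xi)$. A basis of relatively compact neighbourhoods $W$ of $\xi$ is given by three conditions:

* $\mathrm{Im}\,\zeta(q)>\lambda$ for the generators $q\ne1$ of $\overline M_{X,x}$;
* $\mathrm{Im}\,\zeta|_{\mathbb Z^k}$ lies in a small ball;
* $\mathrm{Re}\,\zeta$ lies in a small ball.

In the coordinates $z$, the set $W\cap T_\nu$ is convex. It has diameter $O(y)$ by (3.1).

It is also nonempty for large $\nu$. Choose $e\in\mathrm{Hom}(\overline M_{X,x},\mathbb R_{\ge0})$ exceeding $\lambda$ on the generators. For large $\nu$ we have $\eta_\nu-e|_P\in\sigma$. By exactness, this element extends to some $e'\in\mathrm{Hom}(\overline M_{X,x},\mathbb R_{\ge0})$. Take $\mathrm{Im}\,\zeta=e+e'$ on $\overline M_{X,x}$, and the other coordinates as at $\xi$. Thus $\mathbb K\to\mathcal A_\xi$ is injective.

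Let $u$ be a moderate form on a neighbourhood of $\overline W$. Let $k_\nu$ be the radial homotopy operator centred at a point $p_\nu\in W\cap T_\nu$. Its norm on each $C^j$ is $O(y)$, so it preserves moderate and negligible sequences. The identities $u=dku+kdu$ in positive degree and $u=u(p_\nu)+kdu$ in degree zero prove the lemma. ∎

Put $A^\bullet=\Gamma(Z,\mathcal A^\bullet\otimes H_{\mathbb R})$ and $V_m=H^m(Z,H_{\mathbb R})$. Since $Z$ is compact, the lemma gives
$$H^m(A^\bullet)=V_m\otimes_{\mathbb R}\mathbb K.\tag{3.3}$$

A section of $\mathcal A^{2n}$ with compact support in a chart has a representative supported in a fixed compact subset of $T^{\log}$. Integrating over $T_\nu$ gives an element of $\mathbb K$. It is independent of the representative by (3.1), and independent of the chart by change of variables under lifts.

Partitions of unity now define $\int:\Gamma(Z,\mathcal A^{2n})\to\mathbb K$, and Stokes' formula holds. On cohomology, $\int=\mathrm{Tr}\otimes\mathbb K$. Indeed, by (L2), $H^{2n}(Z,\mathbb R)$ is spanned by ordinary forms with small compact support in the strict locus. There the charts are products, and $\int$ is the ordinary integral.

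## 4. Metrics

**Lemma 4.1.** *The class $\tau^*\kappa$ is represented by a real closed form $\Omega\in\Gamma(Z,\mathcal A^{1,1})$. It can be chosen so that it is locally represented, for large $\nu$, by Kähler forms $\Omega_\nu\ge cy^{-3}\sum i\,dz_j\wedge d\bar z_j$.*

*Proof.* A Kähler class on $X$ is given by local strictly plurisubharmonic potentials $\varphi_\alpha\in C^\infty_X$ whose differences are real parts of holomorphic functions. The forms $i\partial\bar\partial\varphi_\alpha$ glue to $\Omega^0\in\Gamma(Z,\mathcal A^{1,1})$. The usual Čech–de Rham computation, carried out in the resolution $\mathcal A^\bullet$, shows that its class is $\tau^*\kappa$.

Cover $X$ by finitely many charts, with coordinates $z^\beta$. Choose subordinate functions $\rho_\beta\in C^\infty_X$ that are squares of real functions and have positive sum. Put
$$\psi_\beta=\sum_j(\mathrm{Im}\,z_j^\beta)^2,\qquad\psi=\sum_\beta\rho_\beta\psi_\beta,\qquad\Omega=\Omega^0+y^{-3}\,i\partial\bar\partial\psi .$$

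Work near a point, in one chart $T\subset\mathbb C^l$. Extend $\varphi_\alpha$ to a strictly plurisubharmonic function near that point of $\mathbb C^l$. Extend each $\rho_\beta$ as a square, and transport each $\psi_\beta$ by a lift.

For a $(1,0)$-vector $v$ tangent to $T_\nu$, let $|v|$ be its norm in the coordinates $z$, and $|v|_e$ its Euclidean norm in $\mathbb C^l$. Then
$$\partial\bar\partial\varphi_\alpha(v,\bar v)\ge c|v|_e^2,\qquad|\partial\rho_\beta(v)|\le C|v|_e,\qquad|\partial\bar\partial\rho_\beta(v,\bar v)|\le C|v|_e^2 .$$
By (3.1) and the bounds on lifts and their inverses,
$$\psi_\beta\le Cy^2,\qquad|\partial\psi_\beta(v)|\le Cy|v|,\qquad\partial\bar\partial\psi_\beta(v,\bar v)\ge c|v|^2 .$$
Hence
$$\partial\bar\partial\psi(v,\bar v)\ge c|v|^2-Cy|v||v|_e-Cy^2|v|_e^2\ge\tfrac c2|v|^2-C'y^2|v|_e^2 .$$
After multiplication by $y^{-3}$, the negative term is absorbed by $\partial\bar\partial\varphi_\alpha$ for large $\nu$. ∎

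By (3.2) we may identify $\mathcal V=\mathcal A\otimes_{\mathbb R}H_{\mathbb R}$ with $\mathcal A\otimes_{\mathcal O_X}\mathcal E$. So $\mathcal V$ carries a filtration $F$ and a conjugation.

**Lemma 4.2.** *We have $\mathcal V=\bigoplus_{a+b=w}\mathcal V^{a,b}$, where $\mathcal V^{a,b}=F^a\cap\overline{F^b}$. The Hodge form $h$, equal to $i^{a-b}S(u,\bar v)$ on $\mathcal V^{a,b}$, is positive. Locally these data are represented by smooth families of polarized Hodge structures on $T_\nu$.*

*Proof.* Use a chart centred at $x$. Since $\check{\mathcal D}$ is smooth, $\Psi$ extends to a holomorphic map $\widetilde\Psi:(T,x)\to\check{\mathcal D}$. Then $F$ is represented by
$$F_\nu=\exp(N(\zeta))\widetilde\Psi|_{T_\nu}.$$
This map need not be horizontal. We compare it with the finitely many maps
$$F_G=\exp(N(\zeta))\,(\Psi\circ r_G).$$
Each $F_G$ is horizontal, by (2.1) and the equivariance of $r_G$.

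Take a toric resolution of $T$ and a point over $x$. The primitive generators $h_1,\dots,h_r$ of the cone of that point have sum in the interior of $\mathrm{Hom}(\overline M_{X,x},\mathbb R_{\ge0})$. Near the point, $F_G$ has the form in (H1). Its logarithms are the $N(h_j)$, and its limit filtration is $\exp(N(\zeta_0))\Psi(x)$ for a constant $\zeta_0$. These data form a nilpotent orbit by (2.2). So $F_G$ takes values in $\mathcal D$ near the point.

For bounded $\mathrm{Re}\,\zeta$, (H3) bounds the distance from $F_G$ to a fixed point of $\mathcal D$ by $C\log(2+|\zeta|)$ on a smaller neighbourhood. Hodge metrics at distance $\delta$ are comparable within a factor $e^{C\delta}$. The resolution is proper, so (3.1) gives
$$y^{-C}\le h_{F_G}\le y^C\tag{4.1}$$
in a flat frame, on the part of $T_\nu$ near any given point of $Z$ over $x$.

For $p$ in this set, choose $G$ by Lemma 3.1. Then $\widetilde\Psi(p)=g\,\Psi(r_G(p))$ for some $g\in\mathrm{Aut}(V_{\mathbb C},S)$ with $|g-1|\le Ce^{-cy}$. Hence $F_\nu(p)=g'F_G(p)$, where $g'=e^{N(\zeta)}ge^{-N(\zeta)}$. By nilpotence, (3.1) and (4.1), the norm of $g'-1$ for the Hodge metric of $F_G(p)$ is at most $y^Ce^{-cy}$.

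Since $\mathcal D$ is homogeneous, there is a uniform $\varepsilon>0$ with the following property. If $F'\in\mathcal D$ and $\|g'-1\|_{F'}<\varepsilon$, then $g'F'\in\mathcal D$, and the two Hodge metrics are comparable within a factor $2$. So for large $\nu$, $F_\nu$ takes values in $\mathcal D$ and satisfies (4.1).

It remains to see that the Hodge projectors are moderate. Apply $\exp(N(\zeta))$ to holomorphic frames of $\widetilde\Psi$ to get frames of $F_\nu$. Let $U$ be the square matrix whose columns are the resulting frames of $F_\nu^a$ and $\overline{F_\nu^{w+1-a}}$. It is moderate. Its two blocks are orthogonal for the Hodge metric, and each is bounded below by $y^{-C}$. Thus $|U^{-1}|\le y^C$, so $U^{-1}$ is moderate. The projectors and $h$ are then moderate too. ∎

## 5. The Hodge theorem over $\mathbb K$

Let $\mathcal B$ be a locally free $\mathcal A$-module of rank $r$ with a positive Hermitian form $h$. On $\Gamma=\Gamma(Z,\mathcal B)$ put $\langle u,v\rangle=\int h(u,v)\,\Omega^n/n!$.

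Differential operators with coefficients in $\mathcal A$ have formal adjoints, by Stokes' formula. Such an operator is of *Laplace type* if its principal part is $-\sum g^{jk}\partial_j\partial_k$, where $g$ is the Riemannian metric of $\Omega$.

**Proposition 5.1.** *The product on $\Gamma$ is positive definite. If $\Delta$ is formally self-adjoint of Laplace type and $\dim_{\mathbb K}\ker\Delta<\infty$, then $\Gamma=\ker\Delta\oplus\operatorname{im}\Delta$.*

The local manifolds $T_\nu$ need not glue. The proof therefore transfers $\Delta$ to a sequence of actual operators on a fixed torus.

*Proof.* **Step 1: embedding the sections.** Let $\Theta=(\mathbb R/\mathbb Z)^{2n}$, with Sobolev norms $\|\cdot\|_k$. Let $\mathcal G$ be the space of sequences in $C^\infty(\Theta)$ whose Sobolev norms are all moderate, modulo those whose Sobolev norms are all negligible. By Sobolev embedding, we could use $C^k$ norms instead. The $L^2$ product on $\mathcal G$ is positive definite, because $\|v\|_k^2\le C_k\|v\|_0\|v\|_{2k}$.

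Cover $Z$ by finitely many sets $Z_\alpha=W_\alpha\cap T_t$, with each $W_\alpha$ relatively compact in a chart. We require that $z$ be single-valued and $O(y)$ on $W_\alpha\cap T_\nu$, and that $\mathcal B$ have an orthonormal frame on $Z_\alpha$. For a large constant $C_0$, the map $z/(C_0y)$ embeds $W_\alpha\cap T_\nu$ in $\Theta$. This rescaling preserves moderate and negligible sequences.

For $u$ with compact support in $Z_\alpha$, define $j_\alpha u\in\mathcal G^r$ as follows: take its coefficients in the frame, multiply by the square root of the volume density, and extend by zero. The adjoint $j_\alpha^*$ restricts to $Z_\alpha$ and divides by the same square root. With $\mathbf G=\bigoplus_\alpha\mathcal G^r$, define
$$J:\Gamma\to\mathbf G,\quad Ju=(j_\alpha\chi_\alpha u)_\alpha,\qquad J^*v=\sum_\alpha\chi_\alpha j_\alpha^*v_\alpha .$$
Then $J^*J=1$. So $J$ is an isometry, which proves the first assertion. Also $\Pi=JJ^*$ is an orthogonal projection.

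**Step 2: an actual elliptic operator.** Call an operator on $\mathbf G$ *tame of order $\le m$* if it is induced by a sequence of operators on smooth functions that have formal adjoints and satisfy the following bound. For every $k\ge0$, the operators and their adjoints are bounded $H^{k+m}\to H^k$, with moderate norms. Adjoints of tame operators are tame, and orders add under composition.

Let $E$ be a differential operator of order $\le m$ with compact support in $Z_\alpha$. Then $j_\alpha E\chi_\beta j_\beta^*$ is tame of order $\le m$. Indeed, a partition of unity writes it as a finite sum of operators $v\mapsto a\,\partial^\gamma(v\circ\phi)$. Here $|\gamma|\le m$, the map $\phi$ is a rescaled lift, and $a$ is moderate with compact support in the domain of $\phi$. The chain rule and change of variables give the bounds. In particular $\Pi$ is tame of order $0$.

On the summand $\alpha$, let $\Delta_0=-\sum\partial_jg_\alpha^{jk}\partial_k$. Here $(g_\alpha^{jk})$ is moderate, real symmetric, $\ge y^{-C}$, and equal to a representative of the inverse metric near the support of $\chi_\alpha$. Such a matrix is obtained by interpolating with the identity matrix.

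Comparing principal parts gives $\Delta_0j_\alpha\chi_\alpha-j_\alpha\chi_\alpha\Delta=j_\alpha E_\alpha$, with $E_\alpha$ of order $\le1$. So $\Delta_0\Pi\equiv J\Delta J^*$ modulo tame operators of order $\le1$. Taking adjoints and multiplying by $\Pi$ gives $\Pi\Delta_0\equiv\Pi\Delta_0\Pi\equiv J\Delta J^*$. Therefore
$$L:=J\Delta J^*+(1-\Pi)(\Delta_0+1)(1-\Pi)=\Delta_0+B,$$
with $B$ tame of order $\le1$.

The operator $L$ commutes with $\Pi$. On $J\Gamma$ it is identified with $\Delta$. On $\ker\Pi$ it satisfies $\langle Lv,v\rangle\ge\langle v,v\rangle$. So $\ker L=J\ker\Delta$ is finite-dimensional.

Since $B$ is self-adjoint on $\mathbf G$, we may replace a representative $B_\nu$ by $(B_\nu+B_\nu^*)/2$. Then, for almost all $\nu$, the operator $L_\nu=\Delta_{0,\nu}+B_\nu$ is self-adjoint with domain $H^2$ and has compact resolvent, by the Kato–Rellich theorem. By elliptic regularity for $\Delta_{0,\nu}$, its eigenfunctions are smooth, and $u$ is smooth whenever $L_\nu u$ is.

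Pair $\partial^\gamma L_\nu u$ with $\partial^\gamma u$ and sum over $|\gamma|\le k$. The operators $[\partial^\gamma,\Delta_0]$ and $\partial^\gamma B$ are tame of order $\le k+1$. So
$$\|u\|_{k+1}^2\le y^{C_k}\big(\|L_\nu u\|_k+\|u\|_{k+1}\big)\|u\|_k .$$
Induction on $k$ gives, for each $k$ and almost all $\nu$,
$$\|u\|_{k+1}\le y^{C_k'}\big(\|L_\nu u\|_k+\|u\|_0\big)\quad\text{for all smooth }u.\tag{5.1}$$

**Step 3: a spectral gap.** Order the eigenvalues of $L_\nu$ so that $|\lambda_{1,\nu}|\le|\lambda_{2,\nu}|\le\cdots$, with orthonormal eigenfunctions $e_{j,\nu}$. If $\lambda_j$ is negligible, then (5.1) shows that $e_j$ is moderate. It is then a unit vector in $\ker L$.

Since $\ker L$ is finite-dimensional, the negligible eigenvalues are $\lambda_1,\dots,\lambda_b$ for some finite $b\ge0$. Hence $|\lambda_{b+1,\nu}|\ge y^{-C}$ for some $C$ and almost all $\nu$.

For moderate $v$, the spectral theorem now gives
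$$v_\nu=\sum_{j\le b}\langle v_\nu,e_{j,\nu}\rangle e_{j,\nu}+L_\nu u_\nu,\qquad\|u_\nu\|_0\le y^C\|v_\nu\|_0 .$$
By (5.1), $u$ is moderate. So $\mathbf G=\ker L+\operatorname{im}L$. Applying $J^*$ and using $J^*L=\Delta J^*$ gives $\Gamma=\ker\Delta+\operatorname{im}\Delta$. The two summands are orthogonal. ∎

## 6. Proof of Theorem A over a log point

### 6.1. A polarized Hodge structure over $\mathbb K$

Give $\mathcal A^{p,q}\otimes\mathcal V^{a,b}$ the total type $(p+a,q+b)$. Filter $A^\bullet$ by the first index.

The module $F^a\mathcal V$ is generated by holomorphic sections that satisfy Griffiths transversality. This fact and its conjugate show that
$$d=D'+D'',\qquad D'=\nabla^{1,0}+\bar\theta,\qquad D''=\nabla^{0,1}+\theta .$$
Here $\nabla$ preserves each $\mathcal V^{a,b}$, and $\theta:\mathcal V^{a,b}\to\mathcal A^{1,0}\otimes\mathcal V^{a-1,b+1}$ is linear. The operators $D'$ and $D''$ have total types $(1,0)$ and $(0,1)$. So $d^2=0$ gives $D'^2=D''^2=D'D''+D''D'=0$.

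Let $\Lambda$ be the adjoint of $\Omega\wedge$. Deligne's Kähler identities [Zu, §2] hold:
$$[\Lambda,D'']=-iD'^*,\qquad[\Lambda,D']=iD''^*.\tag{6.1}$$
To see this, take the local representatives of Lemmas 4.1 and 4.2. Define $\nabla_\nu,\theta_\nu,\bar\theta_\nu$ as the corresponding components of the flat connection. Since $S$ is flat, $\nabla_\nu$ is unitary and $\bar\theta_\nu$ is the Hermitian adjoint of $\theta_\nu$.

The identities for $\nabla_\nu$ hold for any unitary connection on a Kähler manifold. Those for $\theta_\nu,\bar\theta_\nu$ are pointwise linear algebra. Neither uses integrability. So (6.1) holds for the representatives, and hence over $\mathcal A$.

It follows formally that $\Delta=dd^*+d^*d$ equals $2\Delta_{D'}$ and $2\Delta_{D''}$. It preserves total types and commutes with $\Omega\wedge$ and $\Lambda$.

By positive definiteness, harmonic forms are closed and coclosed, so they inject into cohomology. By (3.3), $\ker\Delta$ is finite-dimensional. Proposition 5.1 therefore applies. Writing $\mathcal H$ for harmonic forms, we obtain
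$$V_m\otimes\mathbb K=\bigoplus_{p+q=w+m}\mathcal H^{p,q},\qquad H^m(\mathrm{Gr}_F^pA^\bullet)=\mathcal H^{p,w+m-p}.\tag{6.2}$$
Conjugation exchanges $\mathcal H^{p,q}$ and $\mathcal H^{q,p}$. The filtration induced by $F$ on cohomology is the Hodge filtration of this decomposition.

The $\mathfrak{sl}_2$-action on harmonic forms gives hard Lefschetz for $\kappa$ over $\mathbb K$, and hence over $\mathbb R$. This proves part (2).

For a primitive form $u$ of degree $j$ and total type $(p,q)$, the pointwise Hodge–Riemann formula gives
$$(-1)^{j(j-1)/2}\,i^{p-q}\int\Omega^{n-j}\wedge S(u\wedge\bar u)=(n-j)!\,\langle u,u\rangle .$$
Thus $S_m$ polarizes the decomposition (6.2) over the ordered field $\mathbb K_{\mathbb R}$.

### 6.2. Comparison of the Hodge filtrations

The map (3.2) induces a filtered map $\tau^{-1}\mathrm{DR}\to\mathcal A^\bullet\otimes H_{\mathbb R}$. It gives
$$\gamma:H^m(X,\mathrm{DR})\otimes\mathbb K\to H^m(A^\bullet),\qquad\gamma_p:H^m(X,\mathrm{Gr}^p_F\mathrm{DR})\otimes\mathbb K\to H^m(\mathrm{Gr}^p_FA^\bullet).$$
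The map (3.2) carries the resolution in (L3) to that of Lemma 3.3. So $\gamma$ is the specialization of $\iota$ at $\zeta=i\eta$. In particular it is an isomorphism.

**Lemma 6.1.** *Each $\gamma_p$ is injective.*

*Proof.* We first recall why $X$ is Cohen–Macaulay with dualizing sheaf $\omega^n_{X/s}$. If $P$ is trivial, $X$ is smooth. Otherwise, base change along a local homomorphism $P\to\mathbb N$. As $f$ is saturated, this changes neither the analytic space $X$ nor $\omega^n_{X/s}$.

In a chart, $T_s$ is now the reduced toric boundary, and it is a principal divisor. The toric variety $T$ is Cohen–Macaulay with dualizing sheaf $\omega_T^{n+1}(-T_s)$, where $\omega^{n+1}_T$ denotes log forms. Adjunction gives the claim locally. The local identifications are the canonical ones on the dense strict locus, so they glue.

By Serre duality [RR], $H^n(X,\omega^n_{X/s})$ is a line. Moreover $S$ and the wedge product induce a perfect pairing
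$$H^m(X,\mathrm{Gr}^p_F\mathrm{DR})\times H^{2n-m}(X,\mathrm{Gr}^{n+w-p}_F\mathrm{DR})\to H^n(X,\omega^n_{X/s}).$$

This line surjects onto $H^{2n}(X,\omega^\bullet_{X/s})$. For constant coefficients, $\gamma$ is an isomorphism and $\int$ is nonzero. Hence $\int\circ\gamma$ is nonzero on the line. Since (3.2) is multiplicative, the pairing
$$(u,v)\mapsto\int S(\gamma_pu\wedge\gamma_{n+w-p}v)$$
is a nonzero multiple of the perfect pairing above, extended to $\mathbb K$. So $\gamma_p$ is injective. ∎

Put $b_m=\dim V_m$. By the lemma and (6.2),
$$b_m\le\sum_p\dim H^m(X,\mathrm{Gr}_F^p\mathrm{DR})\le\sum_p\dim_{\mathbb K}H^m(\mathrm{Gr}_F^pA^\bullet)=b_m .$$
So the spectral sequence degenerates, and every $\gamma_p$ is bijective. The filtered map $\gamma$ is then a filtered isomorphism, by dimensions.

Write the Hodge filtration on $\mathcal O^{\log}_{s,t}\otimes V_m$ as $\exp(N(\zeta))F_0$, where $N$ now denotes the monodromy logarithms on $V_m$. We have proved:
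$$\exp(iN(\eta))F_0\ \text{ is a Hodge structure on }V_m\otimes\mathbb K\text{ polarized by }S_m.\tag{6.3}$$

### 6.3. Return to the real numbers

The form $S_m$ is invariant under monodromy. So (6.3) implies that $F_0$ lies in the compact dual $\check{\mathcal D}$ for $(V_m,S_m)$.

Choose a basis $e_1,e_2,\dots$ of $V_m\otimes\mathbb C$ such that each $F_0^p$ is spanned by an initial segment. Let $p(j)$ be the largest $p$ with $e_j\in F_0^p$. For an isometry $g$, consider the Hermitian matrix
$$\big(i^{-w-m}S_m(ge_a,\overline{ge_b})\big)_{a,b}.$$
By Gram–Schmidt, $gF_0$ is a polarized Hodge structure if and only if, for every $j$, the $j$-th leading principal minor is nonzero of sign $(-1)^{p(1)+\dots+p(j)}$. This criterion holds over any ordered field.

For $g=\exp(iN(\eta))$, these minors are fixed real polynomials in $\eta$. So (6.3) implies that $\exp(iN(\eta_\nu))F_0\in\mathcal D$ for almost all $\nu$.

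The data $N,F_0,S_m$ do not depend on the sequences chosen in §3.1, and those sequences were arbitrary. Applying the result to a hypothetical sequence of counterexamples, we conclude:

> For every compact $\Sigma\subset\sigma^\circ$ there is $y_0$ such that $\exp(iyN(\eta))F_0\in\mathcal D$ for all $\eta\in\Sigma$ and all $y\ge y_0$.

Take $\Sigma$ to be the segment joining two points $\eta',\eta''\in\sigma^\circ$. Griffiths transversality was checked in §2, and real isometries preserve $\mathcal D$. So $(N(\eta'),N(\eta'');F_0)$ is a nilpotent orbit.

Any two points of $\sigma^\circ$ lie in the relative interior of such a segment. By (H2), $W(N(\eta))$ is therefore independent of $\eta\in\sigma^\circ$, and each $(N(\eta);F_0)$ is a nilpotent orbit. Now apply the converse direction of (H2) to generators of $\sigma$. It shows that the whole cone defines a nilpotent orbit with $F_0$. This is the positivity axiom (2.2) on $s$. So Theorem A holds over a log point. ∎

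## 7. Proof of Theorem A over any base

**Part (1).** We use Deligne's length argument [De]. Fix $s\in Y$ with maximal ideal $\mathfrak m$. Let $Y_k$ be the subspace defined by $\mathfrak m^k$, with the induced log structure. Write $\ell_k$ for its length, and put $X_k=X\times_YY_k$.

The complex $\mathrm{Gr}^p_F\mathrm{DR}$ is a bounded complex of $Y$-flat coherent sheaves with $\mathcal O_X$-linear differential. Near $s$, its derived direct image is represented, compatibly with base change, by a bounded complex $E_p^\bullet$ of finite free modules whose differentials vanish at $s$.

By §6, $\sum_p\operatorname{rank}E_p^m=b_m$. Applying (L3) to $X_k\to Y_k$ gives
$$b_m\ell_k=\operatorname{length}H^m(X_k,\mathrm{DR})\le\sum_p\operatorname{length}H^m(E^\bullet_p/\mathfrak m^k)\le b_m\ell_k .$$
Both inequalities are therefore equalities.

The second equality shows that the differentials of $E_p^\bullet$ vanish modulo every $\mathfrak m^k$. So they vanish near $s$. Hence the $E_1$-terms are locally free and commute with base change.

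The first equality gives degeneration over each $Y_k$. By induction on $r$, each differential $d_r$ over $Y$ vanishes modulo every $\mathfrak m^k$, and so is zero.

**Part (2).** This is checked on fibres, where it was proved in §6.1.

**Part (3).** By part (1), $F$ is a filtration by subbundles, and it restricts to the Hodge filtration of each fibre. Positivity at each point is therefore given by §6.3. Griffiths transversality was checked in §2. It remains to prove orthogonality, which is not a pointwise condition when $Y$ is nonreduced.

Since $\kappa$ vanishes in $R^2f_*\mathcal O_X$, multiplication by $\kappa$ sends $F^p$ to $F^{p+1}$. The hard Lefschetz isomorphism $\kappa^k$ thus sends $F^p$ into $F^{p+k}$. These subbundles have the same rank by §6, so it sends $F^p$ onto $F^{p+k}$. Hence the Lefschetz decomposition is compatible with $F$.

It follows that $S_m$ on $F^p\times F^q$ factors through $F^{n+p+q-w-m}R^{2n}f_*\omega^\bullet_{X/Y}$. This sheaf is zero when $p+q>w+m$. ∎

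## 8. Proofs of the consequences

*Proof of Corollary B.* The assertion is Kummer étale local on the base. A proper, log smooth, exact morphism becomes saturated Kummer étale locally on the base [IKN, Appendix, A.4]. For a saturated morphism, the Kummer étale Hodge filtration is the pullback of the ordinary one [FN1, Theorem 2.5(3)]. Now apply Theorem A with $H=\mathbb Z$. ∎

*Proof of Theorem C.* (1) Take $H=\mathbb R$. By (6.1) and Proposition 5.1, the commutative differential graded $\mathbb K$-algebra $A^\bullet$ satisfies the $\partial\bar\partial$-lemma. It is therefore formal, by the argument of [DGMS].

The complex $\mathcal A^\bullet$ is a fine multiplicative resolution of $\mathbb K$ on the compact manifold $Z$. Both $\mathcal A^\bullet$ and the sheaf of Sullivan forms over $\mathbb K$ map quasi-isomorphically to their tensor product. So $A^\bullet$ is a $\mathbb K$-model of the rational homotopy type of $Z$. Formality descends from $\mathbb K$ to $\mathbb Q$ [HS, Corollary 6.9].

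(2) Choose a positive metric on $\mathcal L$, and use its local weights as the potentials $\varphi_\alpha$ in Lemma 4.1. Multiply the metric on $\mathcal A\otimes\mathcal L$ by $\exp(-y^{-3}\psi)$. This factor is moderate and positive, because $\psi=O(y^2)$. The new metric has curvature $-i\Omega$.

The identities (6.1) hold for forms with values in $\mathcal V\otimes\mathcal L$. In degree $m$ they give the Bochner–Kodaira–Nakano formula
$$\Delta_{D''}=\Delta_{D'}+(m-n).$$
For $m>n$, the operator $\Delta_{D''}$ is thus injective, and so bijective by Proposition 5.1. Hence the $D''$-cohomology vanishes in these degrees. The proof of Lemma 6.1, pairing with the twist by $\mathcal L^{-1}$, embeds $H^m(X,\mathrm{Gr}_F^p\mathrm{DR}\otimes\mathcal L)\otimes\mathbb K$ into that cohomology. ∎
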